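\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\FL}{\mathcal{F}L^{s,p}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}'}
\newcommand{\so}{\mathfrak{so}(d)}
\newcommand{\eps}{\varepsilon}
\newcommand{\ft}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}

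\begin{document}

\title[Periodic KdV systems below $H^{-1/2}$]{On the well-posedness of periodic KdV systems below $H^{-\frac12}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Hamiltonian systems of Korteweg-de Vries (KdV) equations with a common dispersion on the circle, such as the matrix KdV equation and the Majda-Biello system. They are known to be well-posed in $H^{-\frac12}(\T)$, whereas the scalar equation is well-posed down to $H^{-1}(\T)$. We prove that $-\frac12$ is the exact threshold for every such system that does not split into scalar equations, including the integrable ones. Below it, the approximations by Fourier truncation diverge instantly for a dense set of data.

The obstruction is the L\'evy area of the primitive of the solution, which takes the place of the momentum in Chapouto's work on the complex-valued modified KdV equation. In Fourier-Lebesgue spaces outside $H^{-\frac12}(\T)$, we show that the solution is a locally Lipschitz function of the data and its area. For two-component systems and for matrix KdV, this gives a necessary and sufficient condition for solvability. Lastly, we construct global dynamics for white noise data and prove the invariance of white noise for all these systems.
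\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Systems of Korteweg-de Vries equations}
We consider the following Cauchy problem on $\T=\R/(2\pi\mathbb Z)$, for an unknown $u$ with values in $\R^d$:
\begin{equation}\label{kdv}
\begin{cases}
\partial_t u+\partial_x^3u=\partial_x(u\circ u),\\
u|_{t=0}=u_0.
\end{cases}
\end{equation}
Here $\circ$ is a bilinear product on $\R^d$ such that $(\xi\circ\eta)\cdot\zeta$ is symmetric in $\xi,\eta,\zeta$. In particular, the matrices $L_\xi$ defined by $L_\xi\eta=\xi\circ\eta$ are symmetric. Smooth solutions conserve the mean, the $L^2$-norm and the Hamiltonian
\[
H(u)=\fint_\T \tfrac12|\partial_xu|^2+\tfrac13(u\circ u)\cdot u\,dx .
\]
\emph{Throughout the paper, data and solutions are real and have mean zero}, and spaces of data are understood accordingly. We only discuss $t\ge0$, since \eqref{kdv} is invariant under $(t,x)\mapsto(-t,-x)$.

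For $d=1$ we recover the KdV equation. Another example is the system of Majda-Biello \cite{MB} with equal dispersion coefficients,
\begin{equation}\label{MB}
\partial_tu_1+\partial_x^3u_1+u_2\partial_xu_2=0,\qquad \partial_tu_2+\partial_x^3u_2+\partial_x(u_1u_2)=0 .
\end{equation}
A third is the completely integrable matrix KdV equation \cite{Lax,Svi},
\begin{equation}\label{matrix}
\partial_tu+\partial_x^3u=3\partial_x(u^2),
\end{equation}
where $u$ takes values in the Hermitian matrices of a fixed size, at least $2\times2$. In this case $\xi\circ\eta=\frac32(\xi\eta+\eta\xi)$ and the inner product is $\tr(\xi\eta)$.

We begin with what is known in the scalar case. Bourgain \cite{B93} proved global well-posedness in $L^2(\T)$. Kenig-Ponce-Vega \cite{KPV} and Colliander-Keel-Staffilani-Takaoka-Tao \cite{CKSTT} reached $H^{-\frac12}(\T)$. Below this space the solution map is not uniformly continuous \cite{B97,CCT}, but the equation remains well-posed. Kappeler-Topalov \cite{KT} showed that the flow extends continuously to $H^\sigma(\T)$ for all $\sigma\geq-1$, and Killip-Vi\c{s}an \cite{KV} gave another proof. This range is sharp by Molinet \cite{Mo}. It contains the support of white noise, whose invariance was proved by Quastel-Valk\'o \cite{QV} and by Oh \cite{OhW}; see also \cite{OQV}.

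The local theory for $\sigma\ge-\frac12$ rests on a bilinear estimate for scalar functions, so it applies to \eqref{kdv} component by component. Oh \cite{Oh1,Oh2} studied \eqref{MB} and proved global well-posedness in $H^\sigma(\T)$ for $\sigma\ge-\frac12$. Yang-Zhang \cite{YZ} determined the thresholds for analytic well-posedness of general two-component systems. These results leave open whether, as for KdV, the exponent $-\frac12$ is only a limitation of the contraction method. The scaling exponent is $-\frac32$, and for \eqref{matrix} the Lax pair suggests $-1$. We are not aware of a result deciding this question for coupled systems, nor of a construction of their dynamics for white noise data. We settle both problems here.

\subsection{The sharp threshold}
Our starting point is an idea of Chapouto \cite{Ch}. The complex-valued modified KdV equation contains a resonant term that vanishes in the real case, namely the solution multiplied by its momentum. The momentum has no sign and is defined only by conditional convergence outside $H^{\frac12}(\T)$. Adapting an argument of Guo-Oh \cite{GO}, she showed that infinite momentum rules out solutions, while a convergent momentum restores them.

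No such term is visible in \eqref{kdv}, but one appears at the second iteration. Let $W=\partial_x^{-1}u$ be the primitive of $u$ with mean zero. We define the \emph{area} of $u$ by
\begin{equation}\label{area}
\A(u)=\fint_\T W\,u^{\mathsf T}dx=\sum_{n\ne0}\frac{\ft u(n)\,\ft u(-n)^{\mathsf T}}{in}\in\so .
\end{equation}
Up to a constant, its entries are the signed areas enclosed by the planar projections of the closed curve $W$. The series converges absolutely on $H^{-\frac12}(\T)$, and it vanishes identically when $d=1$. We also define a linear map $\omega:\so\to\so$ by
\[
\omega(A)=-\frac43\sum_{i,j=1}^dA_{ij}L_{e_i}L_{e_j}.
\]
Thus $\omega(\xi\wedge\eta)=-\frac43[L_\xi,L_\eta]$, where $\xi\wedge\eta=\xi\eta^{\mathsf T}-\eta\xi^{\mathsf T}$. We call the system \emph{coupled} if $\omega\neq0$. Both \eqref{MB} and \eqref{matrix} are coupled. We will see in Section~\ref{sec:nonlinear} that the high frequencies act on the low ones through the term $\omega(\A(u))u$, that is, by a rotation of $\R^d$.

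As in \cite{KT,KV}, rough solutions are understood as limits of smooth ones. Let $P_N$ be the projection onto the frequencies $|n|\le N$. Convergence in $C([0,T];\D)$ means uniform convergence in time against each test function on $\T$.

\begin{definition}
We say that $u_0\in\D(\T)$ \emph{admits a solution} if the smooth solutions of \eqref{kdv} with data $P_Nu_0$ converge in $C([0,T];\D)$ for some $T>0$.
\end{definition}

\begin{theorem}\label{th:sharp}
\textup{(i)} If $\omega=0$, then an orthogonal change of variables turns \eqref{kdv} into $d$ independent KdV or Airy equations. Hence it is globally well-posed in $H^\sigma(\T)$ for $\sigma\ge-1$.

\textup{(ii)} If $\omega\ne0$ and $\sigma<-\frac12$, then the data that admit no solution are dense in $H^\sigma(\T)$. Moreover, for every $T>0$, the solution map on smooth data is discontinuous from $H^\sigma(\T)$ to $C([0,T];\D)$ at every point outside a proper closed subspace.
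\end{theorem}

\begin{remark}
(i) Together with the known local theory, this shows that a coupled system is locally well-posed in $H^\sigma(\T)$ if and only if $\sigma\geq-\frac12$. In particular, the theorem of Kappeler-Topalov is false for the matrix KdV equation.

(ii) The data are explicit. If $[L_\xi,L_\eta]\neq0$, one can take $\sum_{n>N_0}(\xi\cos nx+\eta\sin nx)$ plus a generic trigonometric polynomial. Up to a smooth function, this is a Dirac mass in one direction and a principal value in another.

(iii) For $2\times2$ matrices the analogy with \cite{Ch} is exact. If $v_t+v_{xxx}=6|v|^2v_x$ and $m=\left(\begin{smallmatrix}0&v\\ \bar v&0\end{smallmatrix}\right)$, then $m_x+m^2$ solves \eqref{matrix}. A general system has no such Miura map.
\end{remark}

\subsection{Well-posedness outside $H^{-\frac12}(\T)$}
Our positive results show that the area is the only obstruction. They are set in the Fourier-Lebesgue spaces, with norm $\|f\|_{\FL}=\|\jb n^s\ft f(n)\|_{\ell^p}$. From now on we fix $(s,p)$ such that
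\begin{equation}\label{sp}
-\frac12<s\le-\frac3{10},\qquad -\frac{2s+1}{200}<s+\frac1p<0 .
\end{equation}
We have not optimized this range. What matters is that $\FL(\T)$ contains all distributions with bounded Fourier coefficients, and almost every sample of white noise.

Following the second renormalization in \cite{Ch}, we first subtract the singular term:
\begin{equation}\label{renorm}
\partial_tu+\partial_x^3u=\partial_x(u\circ u)-\omega(\A(u))u .
\end{equation}

\begin{theorem}\label{th:renorm}
There is $C_0>0$ such that, for $\varrho\ge2$ and $T=\varrho^{-C_0}$, the solution map of \eqref{renorm} on smooth data extends to a Lipschitz map from $\{\|u_0\|_{\FL}<\varrho\}$ to $C([0,T];\FL)$.
\end{theorem}

For the matrix equation, \eqref{renorm} is equivalent to \eqref{kdv} through a gauge transform. In general it is not, because the area need not be conserved and $\omega(\A)$ need not generate a symmetry. We therefore treat the area as an additional unknown. Let $\mathcal E=\FL(\T)\times\so$. The pairs $(u_0,\A(u_0))$ with $u_0$ smooth are dense in $\mathcal E$, by Lemma~\ref{lm:area} below.

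\begin{definition}
We say that $f$ has \emph{finite area} if $\A(P_Nf)$ converges as $N\to\infty$. The limit is then denoted by $\A(f)$.
\end{definition}

\begin{theorem}\label{th:lwp}
There is $C_0>0$ such that the following holds for $\varrho\geq2$, $\Lambda\ge1$ and $T=\varrho^{-C_0}\Lambda^{-1}$. The map $(u_0,\A(u_0))\mapsto(u,\A(u))$, defined by the smooth solutions of \eqref{kdv}, has a unique Lipschitz extension
\[
\big\{(u_0,A_0)\in\mathcal E:\ \|u_0\|_{\FL}<\varrho,\ |A_0|<\Lambda\big\}\ni(u_0,A_0)\longmapsto(u,A)\in C([0,T];\mathcal E).
\]
If $u_0$ has finite area and $A_0=\A(u_0)$, then $u(t)$ has finite area and $\A(u(t))=A(t)$ for all $t\in[0,T]$.
\end{theorem}

Thus data with finite area admit a solution. For the main examples the converse also holds.

\begin{theorem}\label{th:iff}
Consider either a coupled system with $d=2$ or the matrix KdV equation \eqref{matrix}. Then $u_0\in\FL(\T)$ admits a solution if and only if $\omega(\A(P_Nu_0))$ converges as $N\to\infty$.
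\end{theorem}

Finally, let $g_n$, $n\ge1$, be independent random vectors in $\mathbb C^d$ whose entries are independent complex Gaussians with mean zero and $\E|g_n^j|^2=1$. Set $g_{-n}=\overline{g_n}$. White noise with mean zero is the law of
\begin{equation}\label{wn}
u_0=\sum_{n\neq0}g_ne^{inx}.
\end{equation}

\begin{theorem}\label{th:wn}
Consider any system \eqref{kdv}. Almost surely, \eqref{wn} has finite area, and the solutions with data $P_Nu_0$ converge in $C([0,T];\FL)$ for every $T>0$. For each $t\geq0$, the limit $u(t)$ has the same law as $u_0$.
\end{theorem}

\begin{remark}
(i) For the scalar equation, the flow on white noise comes from a deterministic well-posedness theory in a space containing its support. Theorem~\ref{th:sharp} shows that this route is closed in $H^\sigma(\T)$ for coupled systems, and its proof shows the same in $\FL(\T)$. The randomness is needed to define the area. For the Gibbs measure of the complex-valued modified KdV equation, the corresponding observation about the momentum is in \cite{Ch}; see also \cite{LPSV}.

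(ii) Restoring continuity by adding the L\'evy area to the data is the basic idea of Lyons' theory of rough paths \cite{Ly}. Here only the total area over a period is needed. Gubinelli \cite{Gu} applied rough path methods to the scalar KdV equation, in the time variable.

(iii) We use the normal form of Babin-Ilyin-Titi \cite{BIT}. Its combination with Fourier restriction norms to obtain nonlinear smoothing is due to Erdo\u{g}an-Tzirakis \cite{ET}. In our setting, smoothing holds modulo a time-dependent rotation, and it replaces the energy estimate for the momentum in \cite{Ch}. The proof of Theorem~\ref{th:wn} uses Bourgain's globalization argument \cite{B94} and the interpolating measures of Oh-Quastel-Valk\'o \cite{OQV}.
\end{remark}

Section~\ref{sec:notation} contains the function spaces and the linear estimates. In Section~\ref{sec:nonlinear}, we isolate the area term and estimate the rest of the nonlinearity. Theorems~\ref{th:renorm} and \ref{th:lwp} are proved in Section~\ref{sec:lwp}, Theorems~\ref{th:sharp} and \ref{th:iff} in Section~\ref{sec:nonexistence}, and Theorem~\ref{th:wn} in Section~\ref{sec:wn}.

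\section{Notation, function spaces and linear estimates}\label{sec:notation}

Implicit constants depend only on $s$, $p$ and the product $\circ$, which we extend bilinearly to $\mathbb C^d$. We write $\PP f=f-\fint f$, $P_{>N}=1-P_N$ and
\[
\LL=\partial_t+\partial_x^3,\qquad S(t)=e^{-t\partial_x^3},\qquad \I F(t)=\int_0^tS(t-t')F(t')\,dt' .
\]
We fix the exponents
\[
\gamma=s+\tfrac12\in(0,\tfrac15],\quad \eps=\tfrac\gamma{100},\quad \delta=2\eps,\quad \theta=10\eps,\quad b=\tfrac12+\delta,\quad\beta=\tfrac12-\theta .
\]
By \eqref{sp}, we have $2<p<\infty$, and H\"older's inequality gives
\begin{equation}\label{emb}
H^s(\T)\subset\FL(\T)\subset H^{-\frac12-\eps}(\T).
\end{equation}

For a function $f(t,x)$, let $f_n(t)=e^{-in^3t}\ft f(t,n)$. We use the norms
\begin{align*}
\|f\|_{X^{\sigma,a}}&=\big\|\jb n^\sigma\|f_n\|_{H^a(\R)}\big\|_{\ell^2},\qquad
\|f\|_{Z}=\big\|\jb n^s\|f_n\|_{H^b(\R)}\big\|_{\ell^p},\\
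\|f\|_Y&=\big\|\jb n^{\frac12-\eps}\big(\|f_n\|_{H^\beta(\R)}+\|\mathcal F_tf_n\|_{L^1(\R)}\big)\big\|_{\ell^2}.
\end{align*}
They depend only on the modulus of the space-time Fourier transform, and $Y\subset L^2_tH^{\frac12-\eps}\cap L^\infty_tH^{\frac12-\eps}$. The spaces of restrictions to $[0,T]$, with the infimum norm, are denoted by $Y(T)$, $Z(T)$ and $X^{\sigma,a}(T)$. We will need Bourgain's estimate \cite{B93}
\begin{equation}\label{L4}
\|f\|_{L^4(\R\times\T)}\lesssim\|f\|_{X^{0,\frac13}} .
\end{equation}

A large area makes the solution rotate on a short time scale. For this reason we also use norms in which time is rescaled:
\begin{gather*}
\|f\|_{X^\sigma_T}=\big\|\jb n^\sigma\|f_n(T\,\cdot)\|_{H^b(0,1)}\big\|_{\ell^2},\qquad
\|f\|_{Z_T}=\big\|\jb n^s\|f_n(T\,\cdot)\|_{H^b(0,1)}\big\|_{\ell^p},\\
\|R\|_{*}=\|R\|_{L^\infty(0,T)}+T\|R'\|_{L^\infty(0,T)},
\end{gather*}
the last one for matrix-valued functions of time. The spaces $X^\sigma_T$ and $Z_T$ embed into $C([0,T];H^\sigma)$ and $C([0,T];\FL)$, uniformly in $T$, and $\|f\|_{Z_T}\le\|f\|_{X^s_T}$.

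\begin{lemma}\label{lm:linear}
For $0<T\le1$, we have
\begin{gather*}
\|f\|_{Z(T)}\lesssim T^{-\delta}\|f\|_{Z_T},\qquad \|f\|_{Y(T)}\lesssim\|f\|_{X_T^{\frac12-\eps}},\qquad \|\partial_x^{-1}f\|_{Y(T)}\lesssim\|f\|_{Z_T},\\
\|R(t)S(t)f\|_{Z_T}\lesssim\|R\|_*\|f\|_{\FL},\\
\|\I F\|_{X^s_T}\lesssim \min\big(T^\theta\|F\|_{X^{s,-\beta}(T)},\ T\|F\|_{L^\infty([0,T];H^s)}\big).
\end{gather*}
\end{lemma}

\begin{proof}
For $a\geq0$, we have $\|g(\cdot/T)\|_{H^a}\lesssim T^{\frac12-a}\|g\|_{H^a}$, while $\|\mathcal F_tg\|_{L^1}\lesssim\|g\|_{H^b}$ and $\|\mathcal F_t g\|_{L^1}$ is invariant under dilations. With \eqref{emb}, this gives the first line. The second holds because $b\le1$. For the third, we use the standard bound $\|\int_0^tG\|_{H^b(0,1)}\lesssim\|G\|_{H^{b-1}(\R)}$ with $G=TF_n(T\,\cdot)$. Note that $b-1\le-\beta$ and, by duality, $\|G\|_{H^{-\beta}}\lesssim T^\theta\|F_n\|_{H^{-\beta}}$. Also $\|G\|_{L^2}=T^{\frac12}\|F_n\|_{L^2}$.
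\end{proof}

We recall the $L^2$-theory. Bourgain's contraction argument \cite{B93} uses only a bilinear estimate for $\partial_x(fg)$, with $f,g$ scalar and of mean zero, and the conservation of the $L^2$-norm. It therefore gives the following facts.
\begin{itemize}
\item The system \eqref{kdv} is globally well-posed in $L^2(\T)$, and smooth data give smooth solutions. The same holds for \eqref{renorm}, since $\omega(\A(u))$ is antisymmetric and quadratic in $u$, and is bounded on $L^2$.
\item For $u_0\in L^2(\T)$, the solutions of the Galerkin system
\begin{equation}\label{galerkin}
\LL u_N=P_N\partial_x(u_N\circ u_N),\qquad u_N(0)=P_Nu_0,
\end{equation}
converge to the solution of \eqref{kdv} in $C([0,T];L^2)$ for every $T$. Indeed, the contraction estimates are uniform in $N$, and $P_{>N}\to0$ strongly on the spaces of data and of forcing terms.
\end{itemize}

We end with two properties of the area. Let $\A(f,g)=\fint(\partial_x^{-1}f)g^{\mathsf T}dx$.

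\begin{lemma}\label{lm:area}
\textup{(i)} $|\A(f,g)|+|\A(g,f)|\lesssim\|f\|_{\FL}\|g\|_{H^s}$.

\textup{(ii)} For each $\Theta\in\so$, there are trigonometric polynomials $\phi_N$ with frequencies in $\{|n|>N\}$, uniformly bounded Fourier coefficients and $\A(\phi_N)=\Theta$. They tend to $0$ in $\FL(\T)$ and in $H^\sigma(\T)$ for $\sigma<-\frac12$. Consequently, the pairs $(u_0,\A(u_0))$ with $u_0$ smooth are dense in $\mathcal E$.
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{emb}, since $\gamma\geq\eps$. For (ii), note that $\A$ is additive on functions with disjoint frequency supports, and that
\begin{equation}\label{onemode}
\A(\xi\cos nx+\eta\sin nx)=\frac1{2n}\,\xi\wedge\eta .
\end{equation}
If $\Theta=\xi\wedge\eta$, take $\phi_N=c_N\sum_{N<n\le2N}(\xi\cos nx+\eta\sin nx)$ with a suitable $c_N\sim1$. In general, add finitely many such functions on disjoint dyadic blocks. The convergence holds because $s+\frac1p<0$. To approximate $(u_0,A_0)$, add to $P_Ku_0$ a small $\phi_N$ with $N\geq K$ and area $A_0-\A(P_Ku_0)$.
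\end{proof}

\section{Nonlinear estimates}\label{sec:nonlinear}

\subsection{The resonant terms}
Given a smooth function $u$, we set
\begin{equation}\label{vars}
W=\partial_x^{-1}u,\qquad V=\tfrac13\PP(W\circ W),\qquad z=u-V,\qquad\Omega=\omega(\A(u)).
\end{equation}
Integrating by parts, we see that
\begin{equation}\label{Omega}
\Omega=-\frac43\fint L_WL_u\,dx=\frac43\fint L_uL_W\,dx .
\end{equation}

Let $h$ be a scalar function, not necessarily of mean zero. We decompose $\PP(h\,\PP(u\circ u))$ by writing $u\circ u=z\circ z+2z\circ V+V\circ V$. All the operators below have output frequency $n\neq0$.

In the first term, the frequencies satisfy $n=n_1+n_2+n_3$ and $n_2+n_3\neq0$. Separating those with $(n_1+n_2)(n_1+n_3)=0$, we get
\[
\PP\big(h\,\PP(z\circ z)\big)=2\Big(\fint hz\Big)\circ z+\mathcal R(h,z,z)+\N_1(h,z,z),
\]
where
\begin{align*}
\ft{\mathcal R}(n)&=-2\ft h(n)\,\ft z(-n)\circ\ft z(n)-\ft h(-n)\,\ft z(n)\circ\ft z(n),\\
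\ft{\N_1}(n)&=\sum_{\substack{n_1+n_2+n_3=n\\(n_1+n_2)(n_1+n_3)(n_2+n_3)\ne0}}\ft h(n_1)\,\ft z(n_2)\circ\ft z(n_3).
\end{align*}

In the second term, we subtract the contributions in which the frequency of $z$ cancels one of the other four. With $J=\fint L_zL_W\,dx$, this gives
\[
2\PP\big(h\,\PP(z\circ V)\big)=2\Big(\fint hV\Big)\circ z+2\Big(\fint hz\Big)\circ V+\frac43\PP(h\,JW)+\N_2(h,z,W,W).
\]
Here, writing $m_0=-n$,
\begin{gather*}
\ft{\N_2}(n)=\frac23\sum_{k+m_0+m_1+m_2+m_3=0}\mu\ \ft h(m_1)\,\ft z(k)\circ\big(\ft W(m_2)\circ\ft W(m_3)\big),\\
\mu=\mathbf 1_{m_2+m_3\ne0}\big(\mathbf 1_{m_0+m_1\ne0}-\mathbf 1_{k+m_0=0}\big)-\sum_{j=1}^3\mathbf 1_{k+m_j=0},
\end{gather*}
and $k,m_0,m_2,m_3$ are nonzero. The multiplier $\mu$ is bounded, and
\begin{equation}\label{mu}
\mu=0\quad\text{if } k+m_j=0\text{ for some }j\text{ and }|m_i|<|k|\text{ for all }i\neq j .
\end{equation}
For $j=0$, the bracket and the sum both vanish. For $j=1$, we have $m_0+m_1\neq0$ and $m_2+m_3=-m_0\neq0$, so $\mu=1-1$. For $j=2$, we have $m_2+m_3\neq0$ and $m_0+m_1=-m_3\ne0$, so again $\mu=1-1$. The case $j=3$ is the same.

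Set $\mathcal G[h]=\mathcal R+\N_1+\N_2+\PP(h\,\PP(V\circ V))$. We have shown that
\begin{equation}\label{decomp}
\PP\big(h\,\PP(u\circ u)\big)=2\Big(\fint hu\Big)\circ z+2\Big(\fint hz\Big)\circ V+\frac43\PP(h\,JW)+\mathcal G[h].
\end{equation}
We use \eqref{decomp} first with $h=1$. We then use it with $h=W^i$, the $i$-th component of $W$, apply $L_{e_i}$ and sum over $i$. By \eqref{Omega},
\[
\frac43J=\Omega-\frac43\fint L_VL_W,\qquad -\frac43\fint L_WL_z=\Omega+\frac43\fint L_WL_V .
\]
We therefore obtain the identities
\begin{align}
\PP(u\circ u)&=\Omega W+G_0,\label{id0}\\
-\tfrac23\PP\big(W\circ\PP(u\circ u)\big)&=\Omega z+\Omega V-\tfrac23\PP(W\circ\Omega W)+G_1,\label{id1}
\end{align}
where
\begin{align*}
G_0&=\mathcal G[1]-\frac43\Big(\fint L_VL_W\Big)W,\\
G_1&=-\frac23\sum_{i=1}^dL_{e_i}\mathcal G[W^i]+\frac43\Big(\fint L_WL_V\Big)V+\frac89\PP\Big(W\circ\Big(\fint L_VL_W\Big)W\Big).
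\end{align*}
We regard $G_0$ and $G_1$ as polynomials in two independent arguments $(z,W)$. They have degree at most five, are at most quadratic in $z$, and act pointwise in time.

By the Leibniz rule, $\LL V=\frac23\PP(W\circ\LL W)+\partial_x(u\circ u)$. Hence, if $u$ solves \eqref{kdv}, then
\begin{equation}\label{system}
\LL W=\Omega W+G_0,\qquad \LL z=\Omega z+\Omega V-\tfrac23\PP(W\circ\Omega W)+G_1 .
\end{equation}
If $u$ solves \eqref{renorm} instead, all the terms containing $\Omega$ cancel:
\begin{equation}\label{system2}
\LL W=G_0,\qquad\LL z=G_1 .
\end{equation}

\subsection{The multilinear estimates}
The space $Z$ only controls $z$ in $H^{-\frac12-\eps}$. The next proposition shows that $G_0$ and $G_1$ contribute at the higher regularity $H^s$.

\begin{proposition}\label{prop:multi}
We have
\begin{align}
\|\mathcal R(h,z,\wt z)\|_{X^{s,-\beta}}+\|\N_1(h,z,\wt z)\|_{X^{s,-\beta}}&\lesssim\|h\|_Y\|z\|_Z\|\wt z\|_Z,\label{tri}\\
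\|\N_2(h,z,W,\wt W)\|_{X^{s,-\beta}}&\lesssim\|h\|_Y\|z\|_Z\|W\|_Y\|\wt W\|_Y.\label{quad}
\end{align}
\end{proposition}

\begin{proof}
Normalize all the norms on the right to be $1$. By \eqref{emb} and the definition of $Z$,
\begin{equation}\label{zbounds}
\big\|\jb n^{-\frac12-\eps}\|z_n\|_{H^b}\big\|_{\ell^2}\lesssim1,\qquad\|z_n\|_{H^b}\le\jb n^{\frac12-\gamma},
\end{equation}
and likewise for $\wt z$. The second bound gives
\[
\jb n^s\|\mathcal R_n\|_{L^2}\lesssim\jb n^{\frac12-\gamma}\big(\|h_n\|_{L^2}+\|h_{-n}\|_{L^2}\big),
\]
which proves the estimate for $\mathcal R$.

For the other terms, we test against a function $\phi$ with $\|\phi\|_{X^{\frac12-\gamma,\beta}}=1$. We will use that, for $\ell\in\{4,5\}$ and $\Phi\in\R$,
\begin{equation}\label{time}
\Big|\int_\R e^{it\Phi}f_1\cdots f_\ell\,dt\Big|\lesssim\jb\Phi^{-\beta}\prod_{j=1}^\ell\|f_j\|_{H^\beta}.
\end{equation}
Indeed, after passing to the moduli of the Fourier transforms, one factor has frequency at least $|\Phi|/\ell$. We place it in $L^2$ and the others in $L^{2(\ell-1)}\supset H^\beta$. In the same way, if $\mathcal F_tf_1$ is supported in $\{|\tau|\geq L\}$, the integral is bounded by $L^{-b}\|f_1\|_{H^b}\prod_{j\ge2}\|f_j\|_{H^\beta}$.

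\smallskip
\noindent\textbf{Part 1: the term $\N_1$.} We must bound
\[
\sum_{\substack{n_0+n_1+n_2+n_3=0\\ \Phi\ne0}}\int_\R e^{it\Phi}\phi_{n_0}\cdot h_{n_1}\,(z_{n_2}\circ\wt z_{n_3})\,dt,\qquad\Phi=3(n_0+n_1)(n_0+n_2)(n_0+n_3).
\]
We restrict to $K\le\max|n_j|<2K$, with $K\geq 1$ dyadic, and look for a negative power of $K$. Let
\[
a_0(n)=\jb n^{\frac12-\gamma}\|\phi_n\|_{H^\beta},\quad a_1(n)=\jb n^{\frac12-\eps}\|h_n\|_{H^\beta},\quad a_2(n)=\jb n^{-\frac12-\eps}\|z_n\|_{H^b},
\]
and define $a_3$ from $\wt z$ in the same way. These sequences are bounded in $\ell^2$.

\smallskip
\noindent\underline{Case 1.1: $\max(|n_0|,|n_1|)\ge K/8$.}
Let $n_*$ be the larger of $n_0,n_1$ in modulus and $n'$ the other. By \eqref{time} and $|\Phi|\lesssim K^3$, the contribution is at most
\begin{align*}
&CK^{\gamma+3\eps+3\theta}\sum\Big(\frac{K}{\jb{n'}|\Phi|}\Big)^{\frac12}\prod_{j=0}^3a_j(n_j)\\
&\qquad\lesssim K^{\gamma+3\eps+3\theta}\sup_{n_*}\Big(\sum_{n',n_2}\frac K{\jb{n'}|\Phi|}\Big)^{\frac12},
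\end{align*}
by the Cauchy-Schwarz inequality. Put $x_1=n'+n_*$, $x_2=n'+n_2$ and $x_3=n'+n_3$. These are nonzero integers of size $O(K)$, and
\[
|\Phi|=3|x_1x_2x_3|,\qquad x_1+x_2+x_3=2n',\qquad x_2+x_3=n'-n_* .
\]
For fixed $n_*$, any two of them determine all the frequencies.

If $|n'|\ge K/16$, the largest $|x_i|$ is $\gtrsim K$. The summand is then $\lesssim K^{-1}|x_jx_l|^{-1}$, where $x_j,x_l$ are the other two. If $|n'|<K/16$, then $|x_1|\gtrsim K$ and $\max(|x_2|,|x_3|)\gtrsim K$. The summand is then $\lesssim K^{-1}\jb{n'}^{-1}\min(|x_2|,|x_3|)^{-1}$. In both situations the inner sum is $\lesssim K^{-1}\log^2(2K)$. This suffices, since $\gamma+3\eps+3\theta<\frac12$.

\smallskip
\noindent\underline{Case 1.2: $|n_0|,|n_1|<K/8$.}
Now $|n_2|,|n_3|\ge\frac34K$. Thus $|\Phi|\geq|m|K^2$, where $m=n_0+n_1\ne0$. Fix $n_0,n_1$ and put $L=\frac14|m|K^2$. Split $z_{n_2}$ and $\wt z_{n_3}$ into their parts with time frequencies $|\tau|\leq L$ and $|\tau|>L$.

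By the variant of \eqref{time} and the first bound in \eqref{zbounds}, the terms containing a high part contribute at most
\[
CL^{-b}K^{1+2\eps}\|\phi_{n_0}\|_{H^\beta}\|h_{n_1}\|_{H^\beta}\lesssim|m|^{-b}K^{-2\eps}\|\phi_{n_0}\|_{H^\beta}\|h_{n_1}\|_{H^\beta}.
\]
It remains to consider
\[
\Gamma(t)=\sum_{n_2}e^{it\Phi}\,z^{\rm low}_{n_2}\circ\wt z^{\,\rm low}_{n_3},
\]
whose Fourier transform is supported in $\{|\tau|\ge2L\}$. As a function of $n_2$, $\Phi$ is an integer-valued quadratic polynomial, so $\sum_{n_2}\jb{\tau-\Phi}^{-2b}\lesssim1$. We apply the Cauchy-Schwarz inequality, the algebra property of $H^b$ and both bounds in \eqref{zbounds}:
\[
\|\Gamma\|_{L^2}^2\lesssim\sum_{n_2}\|z_{n_2}\|_{H^b}^2\|\wt z_{n_3}\|^2_{H^b}\lesssim K^{2-2\gamma+2\eps}.
\]
Since $H^\beta\cdot H^\beta\subset H^{\frac12-2\theta}$, we deduce that
\begin{align*}
\Big|\int\phi_{n_0}\cdot h_{n_1}\Gamma\,dt\Big|&\lesssim L^{-\frac12+2\theta}K^{1-\gamma+\eps}\|\phi_{n_0}\|_{H^\beta}\|h_{n_1}\|_{H^\beta}\\
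&\lesssim|m|^{-\frac12+2\theta}K^{-\gamma+\eps+4\theta}\|\phi_{n_0}\|_{H^\beta}\|h_{n_1}\|_{H^\beta}.
\end{align*}
Altogether, this case contributes at most
\[
CK^{-\eps}\sum_{n_0,n_1}\frac{a_0(n_0)\,a_1(n_1)}{\jb{n_0}^{\frac12-\gamma}\jb{n_1}^{\frac12-\eps}\jb{n_0+n_1}^{\frac12-2\theta}}\lesssim K^{-\eps}.
\]
The last step holds because the kernel is square-summable, as $2\gamma+2\eps+4\theta<1$. This proves \eqref{tri}.

\smallskip
\noindent\textbf{Part 2: the term $\N_2$.} The factors $\phi,h,W,\wt W$ have frequencies $m_0,m_1,m_2,m_3$. Restrict to $K\le\max|m_j|<2K$, so that $|k|\le8K$. As $\mu$ is bounded, we may replace all space-time Fourier transforms by their moduli.

\smallskip
\noindent\underline{Case 2.1: two of the $|m_j|$ are at least $K^{\frac12}/10$.}
One of the factors $h,W,\wt W$ does not carry either of the two largest $|m_j|$. We place it in $L^\infty_{t,x}$, at the cost of $K^\eps$. We place the other four factors in $L^4_{t,x}$ and use \eqref{L4}. The factor $z$ costs $K^{\frac12+\eps}$, and the two largest frequencies together gain at least $K^{-\frac34+\gamma+\eps}$. The total is $K^{-\frac14+\gamma+3\eps}$, a negative power of $K$.

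\smallskip
\noindent\underline{Case 2.2: three of the $|m_j|$ are less than $K^{\frac12}/10$.}
Let $m_j$ be the remaining frequency. Then $|m_j|\ge K$ and $|k+m_j|\le\frac3{10}K^{\frac12}$. By \eqref{mu}, we may assume that $k+m_j\ne0$. Since $k$ and $m_j$ have opposite signs,
\[
\Big|k^3+\sum_{i=0}^3m_i^3\Big|\ge|k+m_j|\,(k^2-km_j+m_j^2)-\frac{3K^{\frac32}}{1000}\ge\frac{K^2}2 .
\]
We apply \eqref{time}, and sum the two large frequencies in $\ell^2$ and the three small ones in $\ell^1$. The result is
\[
K^{-2\beta}\cdot K^{\frac12+\eps}\cdot K^{-\frac12+\gamma}\cdot K^{\frac32\gamma},
\]
again a negative power of $K$. This proves \eqref{quad}.
\end{proof}

The other terms in $G_0$ and $G_1$ involve at most five factors of $W$ and no derivatives. They are bounded in $L^2_{t,x}\subset X^{s,-\beta}$ by H\"older's inequality and the embedding $H^{\frac12-\eps}\subset L^{10}$. For $h=1$, we use a smooth cutoff in time as an extension.

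We combine these bounds with Lemma~\ref{lm:linear}, noting that $\theta-2\delta\ge\eps$. If $z,\wt z\in Z_T$ and $W,\wt W\in Y(T)$ have norms at most $Q\ge1$, then for $j=0,1$,
\begin{equation}\label{G}
\begin{aligned}
\|\I G_j(z,W)\|_{X^s_T}&\lesssim T^\eps Q^5,\\
\|\I G_j(z,W)-\I G_j(\wt z,\wt W)\|_{X^s_T}&\lesssim T^\eps Q^4\big(\|z-\wt z\|_{Z_T}+\|W-\wt W\|_{Y(T)}\big).
\end{aligned}
\end{equation}

The last estimate of this section allows us to recover $W$ from $z$.

\begin{lemma}\label{lm:bilinear}
For $M\ge1$, we have $\|P_{>M}\partial_x^{-1}(fg)\|_Y\lesssim M^{-\theta}\|f\|_Y\|g\|_Y$.
\end{lemma}

\begin{proof}
We may assume that the space-time Fourier transforms are nonnegative. The operator $P_{>M}\partial_x^{-1}$ maps $L^2$ to $H^{\frac12}$ with norm $O(M^{-\frac12})$, and $H^{\frac12-\eps}\cdot H^{\frac12-\eps}\subset L^2$. With Young's inequality in $\tau$, this handles the $L^1_\tau$ part of the norm. For the other part, we use
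\[
\jb{\tau-n^3}^\beta\lesssim\jb{\tau_1-n_1^3}^\beta+\jb{\tau_2-n_2^3}^\beta+|nn_1n_2|^\beta,\qquad (\tau,n)=(\tau_1+\tau_2,n_1+n_2).
\]
For the first two terms, we place one factor in $L^2_tH^{\frac12-\eps}$ and the other in $L^\infty_tH^{\frac12-\eps}$, and conclude as before. For the third, we note that $|n|^{-\frac12-\eps}|nn_1n_2|^\beta\le M^{-\theta}|n_1n_2|^{\frac12-\eps}$ and apply \eqref{L4} to both factors.
\end{proof}

\section{Local well-posedness}\label{sec:lwp}

Let $u$ be a smooth solution of \eqref{kdv}, and let $z_0$ and $V_0$ be the initial values of the functions in \eqref{vars}. Define the orthogonal matrix $R(t)$ and the remainder $r$ by
\[
R'=\Omega R,\quad R(0)=\mathrm{Id},\qquad z=R(t)S(t)z_0+r .
\]
By \eqref{system},
\begin{equation}\label{r}
r=\I\big(\Omega r+\Omega V-\tfrac23\PP(W\circ\Omega W)+G_1\big).
\end{equation}
Using $W=\partial_x^{-1}(z+V)$ at high frequencies, we also have, for any $M\geq1$,
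\begin{equation}\label{W}
W=P_M\big(S(t)W(0)+\I(\Omega W+G_0)\big)+P_{>M}\partial_x^{-1}z+\tfrac13P_{>M}\partial_x^{-1}(W\circ W).
\end{equation}

To control the area, we write $u=l+w$, where
\[
l=R(t)S(t)u_0,\qquad w=r+V-R(t)S(t)V_0 .
\]
Since $S(t)$ preserves the area,
\begin{equation}\label{transport}
\A(u(t))=R(t)\A(u_0)R(t)^{\mathsf T}+\A(l,w)+\A(w,l)+\A(w,w).
\end{equation}
The last three terms converge absolutely as soon as $w\in H^s$, by Lemma~\ref{lm:area}. Thus the conditionally convergent part of the area is only rotated by the flow.

\begin{proposition}\label{prop:main}
There are $C,C_0>0$ with the following property. Let $\varrho\ge2$, $\Lambda\ge1$ and $0<T\le\varrho^{-C_0}\Lambda^{-1}$. Let $u$ be a smooth solution with $\|u_0\|_{\FL}\le\varrho$ and $|\A(u_0)|\le\Lambda$. Then
\begin{equation}\label{apriori}
\|z\|_{Z_T}+\|W\|_{Y(T)}+\sup_{t\le T}\Big(\|u\|_{\FL}+\big|\A(u)-R\A(u_0)R^{\mathsf T}\big|\Big)\le\varrho^C .
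\end{equation}
If $\wt u$ is another such solution and $D=\|u_0-\wt u_0\|_{\FL}+|\A(u_0)-\A(\wt u_0)|$, then
\begin{equation}\label{diff}
\begin{aligned}
&\|z-\wt z\|_{Z_T}+\|W-\wt W\|_{Y(T)}+\|R-\wt R\|_*\\
&\quad+\sup_{t\le T}\Big(\|w-\wt w\|_{H^s}+\|u-\wt u\|_{\FL}+\Lambda^{-1}|\A(u)-\A(\wt u)|\Big)\le\varrho^CD .
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
Below, $C$ may change from line to line but does not depend on $C_0$. Since $\varrho\geq2$, constants can be absorbed into $\varrho^C$. Set $\kappa=T\Lambda+T^\eps$, so that $\kappa\le2\varrho^{-\eps C_0}$.

\smallskip
\noindent\textbf{Part 1: the a priori bound.}
Suppose that
\begin{equation}\label{boot}
\|r\|_{X^s_T}\le2,\qquad\|W\|_{Y(T)}\le2C_1\varrho^2,
\end{equation}
with $C_1$ to be chosen. Then $\|V\|_{L^\infty L^2}$ and $\|w\|_{L^\infty H^s}$ are at most $\varrho^C$. By \eqref{transport},
\[
\big|\A(u)-R\A(u_0)R^{\mathsf T}\big|\le\varrho^C,\qquad\|\Omega\|_{L^\infty(0,T)}\le\varrho^C\Lambda .
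\]
If $C_0$ is large, it follows that $\|R\|_*\lesssim1$. Since $\|z_0\|_{\FL}\lesssim\varrho^2$, Lemma~\ref{lm:linear} gives $\|z\|_{Z_T}\lesssim\varrho^2$, with a constant independent of $C_1$. We insert these bounds in \eqref{r} and \eqref{W}. By \eqref{G} and Lemmas~\ref{lm:linear} and \ref{lm:bilinear},
\[
\|r\|_{X^s_T}\le\varrho^C\kappa,\qquad \|W\|_{Y(T)}\le C_2\varrho^2+M\varrho^C\kappa+C_2M^{-\theta}\|W\|_{Y(T)}^2,
\]
where $C_2$ does not depend on $C_1$. We take $C_1\geq4C_2$. We then let $M$ be a power of $\varrho$ such that $16\,C_1C_2\varrho^2M^{-\theta}\le1$, and finally take $C_0$ large. This improves \eqref{boot} by a factor of $2$.

Both norms in \eqref{boot} are continuous in $T$, because $u$ is smooth and a dilation of the time variable in $f_n$ by a factor close to $1$ changes the norms by a factor close to $1$. As $T\to0$, the first tends to $0$ and the second is $\lesssim\|W(0)\|_{H^{\frac12-\eps}}\lesssim\varrho$. Increasing $C_1$ if necessary, we obtain \eqref{boot} by continuity, and \eqref{apriori} follows.

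\smallskip
\noindent\textbf{Part 2: the difference.}
Let $\Delta=\|r-\wt r\|_{X^s_T}+\|W-\wt W\|_{Y(T)}+\|R-\wt R\|_*$. By the definitions, Part 1 and \eqref{transport},
\begin{equation}\label{d1}
\begin{aligned}
\|z-\wt z\|_{Z_T}&\le\varrho^C\big(D+\|R-\wt R\|_*+\|r-\wt r\|_{X^s_T}\big),\\
\|w-\wt w\|_{L^\infty H^s}&\le\varrho^C(D+\Delta),\\
\|\A(u)-\A(\wt u)\|_{L^\infty}&\le\varrho^C(D+\Lambda\Delta).
\end{aligned}
\end{equation}
In the equations for $R$ and $r$, every term containing $\Omega$ is integrated in time and gains a factor $T$. Using also \eqref{G}, we find
\[
\|R-\wt R\|_*+\|r-\wt r\|_{X^s_T}\le\varrho^C(D+\kappa\Delta).
\]
By \eqref{d1}, the same bound holds for $\|z-\wt z\|_{Z_T}$. Now \eqref{W}, with $M$ a sufficiently large power of $\varrho$, yields
\[
\|W-\wt W\|_{Y(T)}\le\varrho^C(D+\kappa\Delta)+\tfrac12\|W-\wt W\|_{Y(T)} .
\]
Hence $\Delta\le\varrho^C(D+\kappa\Delta)$, and $\Delta\le2\varrho^CD$ once $C_0$ is large. With \eqref{d1}, this gives \eqref{diff}.
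\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lwp}]
The extension exists and is unique by \eqref{diff} and Lemma~\ref{lm:area}. Along an approximating sequence, $R$ converges uniformly and $w$ converges in $C([0,T];H^s)$. The limit therefore satisfies $u=l+w$ and \eqref{transport}, with $A(t)$ and $A_0$ in place of $\A(u(t))$ and $\A(u_0)$. Expanding $\A(P_Nl+P_Nw)$ and using Lemma~\ref{lm:area}(i), we get
\[
\A(P_Nu(t))-A(t)=R(t)\big(\A(P_Nu_0)-A_0\big)R(t)^{\mathsf T}+o(1)
\]
as $N\to\infty$. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:renorm}]
By \eqref{system2}, the formulas \eqref{r} and \eqref{W} hold for \eqref{renorm} with $\Omega$ replaced by $0$ and $R=\mathrm{Id}$. The proof of Proposition~\ref{prop:main} then applies with $\Lambda=1$ and $D=\|u_0-\wt u_0\|_{\FL}$, and the area is never used.
\end{proof}

\section{Non-existence of solutions}\label{sec:nonexistence}

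We first show that an infinite area moves the solution by a fixed amount in arbitrarily short time. In \cite{GO,Ch}, the corresponding motion is an explicit phase rotation. Here it is governed by a nonlinear equation on the orthogonal group.

\begin{proposition}\label{prop:infinite}
Let $u_{0,j}$ be smooth and converge to $u_0$ in $\FL(\T)$. Suppose that
\[
\Lambda_j:=|\A(u_{0,j})|\to\infty,\qquad \Theta_j:=\Lambda_j^{-1}\A(u_{0,j})\to\Theta,\qquad\omega(\Theta)u_0\ne0 .
\]
Then the corresponding solutions $u_j$ do not converge in $C([0,T];\D)$ for any $T>0$.
\end{proposition}

\begin{proof}
Let $\varrho\geq2$ bound the norms of the data, and set $\tau_0=\varrho^{-C_0}$. Proposition~\ref{prop:main} applies to $u_j$ with $T_j=\tau_0/\Lambda_j$. We rescale time by $t=\tau/\Lambda_j$, with $0\le\tau\le\tau_0$. By \eqref{apriori},
\[
\partial_\tau R_j=\Lambda_j^{-1}\Omega_jR_j=\omega(R_j\Theta_jR_j^{\mathsf T})R_j+O(\varrho^C\Lambda_j^{-1}).
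\]
Hence $R_j$ converges uniformly to the solution of
\[
\partial_\tau R_\infty=\omega(R_\infty\Theta R_\infty^{\mathsf T})R_\infty,\qquad R_\infty(0)=\mathrm{Id}.
\]

Fix $n\ne0$, and let $y_j(\tau)=(W_j)_n(\tau/\Lambda_j)$. By \eqref{system} and \eqref{G},
\[
y_j(\tau)=y_j(0)+\int_0^\tau\Lambda_j^{-1}\Omega_jy_j\,d\tau'+O_{n,\varrho}(T_j^\eps).
\]
The function $R_jy_j(0)$ solves the same equation without the error term, and $\Lambda_j^{-1}\Omega_j$ is bounded. Gronwall's inequality gives
\[
\ft u_j(\tau/\Lambda_j,n)\longrightarrow R_\infty(\tau)\,\ft u_0(n).
\]
Since $R_\infty'(0)=\omega(\Theta)$, we can choose $n$ and $\tau$ so that this limit differs from $\ft u_0(n)$. On the other hand, $\tau/\Lambda_j\to0$, so convergence in $C([0,T];\D)$ would force the limit to be $\ft u_0(n)$.
\end{proof}

Next, we show that the solution depends on the prescribed area.

\begin{proposition}\label{prop:distinct}
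Let $(u,A)$ and $(\wt u,\wt A)$ be the solutions given by Theorem~\ref{th:lwp} for the data $(u_0,A_0)$ and $(u_0,\wt A_0)$. If $u=\wt u$ on some interval $[0,T]$ with $T>0$, then $\omega(A_0-\wt A_0)u_0=0$.
\end{proposition}

\begin{proof}
We may assume that $T$ is small. By \eqref{diff}, the pairs $(z_j,W_j)$ associated with a smooth approximating sequence converge in $Z_T\times Y(T)$. Their limit $(z,W)$ is given by \eqref{vars}, so it is the same for $u$ and $\wt u$. By \eqref{G}, $\I G_0$ also has the same limit along both sequences. Passing to the limit in the first equation of \eqref{system}, we obtain $\I\big(\omega(A-\wt A)W\big)=0$ on $[0,T]$. The integrand is continuous in time, so it vanishes at $t=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sharp}]
(i) If $\omega=0$, the symmetric matrices $L_\xi$ commute. They are therefore diagonal in a common orthonormal basis, which we may take to be $(e_i)$. Then $(e_i\circ e_j)\cdot e_k=0$ unless $j=k$ and hence, by symmetry, unless $i=j=k$. The system splits, and we apply \cite{KT} to each nonlinear component.

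(ii) Choose $\xi,\eta$ with $\omega(\xi\wedge\eta)\neq0$. The trigonometric polynomials $\psi$ with $\omega(\xi\wedge\eta)\psi\ne0$ are dense in $H^\sigma(\T)$. For such a $\psi$ and $N_0\ge\deg\psi$, let
\[
u_0=\psi+\sum_{n>N_0}(\xi\cos nx+\eta\sin nx).
\]
Then $u_0\in\FL(\T)$, and $u_0\to\psi$ in $H^\sigma(\T)$ as $N_0\to\infty$. By \eqref{onemode},
\[
\A(P_Nu_0)=\tfrac12(\log N)\,\xi\wedge\eta+O(1).
\]
By Proposition~\ref{prop:infinite}, $u_0$ admits no solution.

Now let $\psi$ be any smooth function with $\omega(\xi\wedge\eta)\psi\ne0$. Take $\phi_N$ as in Lemma~\ref{lm:area}, with $\Theta=\xi\wedge\eta$. Then $\psi+\phi_N\to\psi$ in $H^\sigma(\T)$ and in $\FL(\T)$, while $\A(\psi+\phi_N)\to\A(\psi)+\Theta$. By Theorem~\ref{th:lwp}, the corresponding solutions converge on a short time interval. By Proposition~\ref{prop:distinct}, there is no interval $[0,T]$ on which their limit equals the smooth solution with data $\psi$.
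\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:iff}]
We may assume that $u_0\ne0$.

\smallskip
\noindent\underline{Case 1: $d=2$.}
Here $\omega$ is a nonzero multiple of the identity on the line $\mathfrak{so}(2)$, and $\omega(\Theta)$ is an invertible matrix for every $\Theta\ne0$. If $\A(P_Nu_0)$ converges, we apply Theorem~\ref{th:lwp}. If it is unbounded, we apply Proposition~\ref{prop:infinite} to a subsequence. If it is bounded and has two limit points, then by Theorem~\ref{th:lwp} and Proposition~\ref{prop:distinct} two subsequences of solutions have different limits on every short interval.

\smallskip
\noindent\underline{Case 2: the matrix equation.}
A direct computation gives $[L_\xi,L_\eta]\zeta=\frac94[[\xi,\eta],\zeta]$. Hence
\[
\omega(\A(u))\zeta=[\M(u),\zeta],\qquad\M(u)=-\frac32\fint[W,u]\,dx .
\]
The matrix $\M(u)$ is skew-Hermitian and traceless. Thus $\omega(\A(P_Nu_0))$ converges if and only if $\M_N:=\M(P_Nu_0)$ does. Moreover, $\M$ is conserved by smooth solutions, since
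\[
\frac d{dt}\fint[W,u]\,dx=2\fint[W,\partial_tu]\,dx=2\fint[u,\partial_x^2u-3u^2]\,dx=0 .
\]
It follows that the solution with data $P_Nu_0$ is
\[
u_N(t)=e^{t\M_N}v_N(t)e^{-t\M_N},
\]
where $v_N$ solves \eqref{renorm} with the same data. By Theorem~\ref{th:renorm}, $v_N$ converges to some $v$ in $C([0,T];\FL)$. If $\M_N$ converges, then so does $u_N$.

For the converse, note that $\tr(\Xi[W,u])=\tr([\Xi,W]u)$ for any matrix $\Xi$. Therefore
\begin{equation}\label{orth}
[\Xi,u_0]=0\quad\Longrightarrow\quad\tr(\Xi\M_N)=0\ \text{ for all }N .
\end{equation}
Suppose that $u_N$ converges in $C([0,T'];\D)$ for some $T'>0$.

If $\M_N$ were unbounded, then along a subsequence $|\M_N|\to\infty$ and $\M_N/|\M_N|\to\Xi$. Evaluating at $t=\tau/|\M_N|$ would give $e^{\tau\Xi}u_0e^{-\tau\Xi}=u_0$ for all $\tau\geq0$. By \eqref{orth}, $\tr\Xi^2=0$, which is impossible for a skew-Hermitian matrix of norm one.

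Thus $\M_N$ is bounded. If $\M$ and $\M'$ are two limit points, then $e^{-t\M'}e^{t\M}-\mathrm{Id}$ commutes with $v(t)$ for small $t$. Dividing by $t$ and letting $t\to0$, we find $[\M-\M',u_0]=0$. By \eqref{orth}, $\tr(\M-\M')^2=0$, so $\M=\M'$.
\end{proof}

\section{Global dynamics and invariance of white noise}\label{sec:wn}

The area is continuous on $L^2(\T)$, so the bounds of Proposition~\ref{prop:main} on $u$ and $\A(u)$ extend to $L^2$-solutions. We abbreviate $\|u\|_{\mathcal E}=\|u\|_{\FL}+|\A(u)|$. Applying \eqref{diff} on consecutive intervals of a fixed length gives the following statement.

\begin{lemma}\label{lm:iterate}
Let $u_j$ be $L^2$-solutions such that $(u_j(0),\A(u_j(0)))$ converges in $\mathcal E$ and $\sup_j\sup_{t\le T}\|u_j(t)\|_{\mathcal E}<\infty$. Then $(u_j,\A(u_j))$ converges in $C([0,T];\mathcal E)$. Any other sequence of $L^2$-solutions whose data have the same limit in $\mathcal E$ converges to the same limit.
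\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:wn}]
\noindent\textbf{Part 1: the area of white noise.}
Let $u_0$ be as in \eqref{wn}. For $\lambda\ge1$, let
\[
u_0^\lambda=\sum_{n\ne0}\frac{g_n}{(1+\lambda^{-2}n^2)^{\frac12}}\,e^{inx},
\]
which belongs to $L^2(\T)$ almost surely. The matrices $\alpha_n=2\operatorname{Im}(g_n\overline{g_n}^{\mathsf T})$, $n\geq1$, are independent and identically distributed, with mean zero and finite moments of all orders. By \eqref{area},
\[
\A(P_Nu_0)=\sum_{n=1}^N\frac{\alpha_n}n,\qquad\A(u_0^\lambda)=\sum_{n\ge1}\frac{\alpha_n}{n(1+\lambda^{-2}n^2)} .
\]
Hence $u_0$ has finite area almost surely. Since $sp<-1$, the norm $\|u_0\|_{\FL}$ has finite moments of all orders. It follows that $(u_0^\lambda,\A(u_0^\lambda))\to(u_0,\A(u_0))$ in $\mathcal E$ in probability as $\lambda\to\infty$. By the Marcinkiewicz-Zygmund inequality, we also have
\begin{equation}\label{moments}
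\sup_{\lambda\geq1}\E\|u_0^\lambda\|_{\mathcal E}^q<\infty\qquad\text{for all }q<\infty .
\end{equation}

\smallskip
\noindent\textbf{Part 2: invariant measures on $L^2$.}
Let $\nu_\lambda$ be the law of $u_0^\lambda$, and set
\[
f_\lambda(u)=\mathbf 1_{\{\fint|u|^2\le\lambda^{4/3}\}}\exp\Big(-\frac1{3\lambda^2}\fint(u\circ u)\cdot u\,dx\Big).
\]
For $1\le N\le\infty$, let $\Upsilon=\lambda^{-\frac12}\|P_Nu_0^\lambda\|_{L^6}$, where $P_\infty=\mathrm{Id}$. At each point, $P_Nu_0^\lambda$ is Gaussian with variance $O(\lambda)$. Minkowski's inequality gives $(\E\Upsilon^q)^{\frac1q}\lesssim\sqrt q$ for $q\geq6$, uniformly in $\lambda$ and $N$. Since $\|u\|_{L^3}^3\le\|u\|_{L^2}^{\frac32}\|u\|_{L^6}^{\frac32}$, we have
\[
|\log f_\lambda(P_Nu^\lambda_0)|\lesssim\lambda^{-\frac14}\Upsilon^{\frac32}
\]
wherever the cutoff does not vanish. The cutoff vanishes with probability $O(\lambda^{-\frac13})$. Consequently,
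\begin{equation}\label{density}
\sup_{\lambda,N}\E f_\lambda(P_Nu_0^\lambda)^2<\infty,\qquad\lim_{\lambda\to\infty}\E|f_\lambda(u^\lambda_0)-1|=0 .
\end{equation}

The Galerkin flow \eqref{galerkin} preserves the Lebesgue measure, the $L^2$-norm and $H$. It therefore preserves $f_\lambda\,d(P_N)_*\nu_\lambda$, whose density is a multiple of
\[
\mathbf 1_{\{\fint|u|^2\le\lambda^{4/3}\}}\exp\Big(-\frac12\fint|u|^2\,dx-\lambda^{-2}H(u)\Big).
\]
As $N\to\infty$, $f_\lambda(P_Nu_0^\lambda)\to f_\lambda(u_0^\lambda)$ almost surely, and hence in $L^1$ by \eqref{density}. The Galerkin solutions converge in $C([0,T];L^2)$. Testing with bounded continuous functions on $L^2$, we conclude that $f_\lambda\,d\nu_\lambda$ is invariant under \eqref{kdv}.

\smallskip
\noindent\textbf{Part 3: passage to the limit.}
Let $u^\lambda$ be the solution with data $u_0^\lambda$, and fix $T>0$. By invariance, \eqref{moments}, \eqref{density} and the Cauchy-Schwarz inequality,
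\[
\E\Big[\mathbf 1_{\{\|u^\lambda(t)\|_{\mathcal E}>\varrho\}}f_\lambda(u_0^\lambda)\Big]\lesssim_q\varrho^{-q}
\]
for all $t$, $\varrho$ and $q$, uniformly in $\lambda$. We apply this bound at the multiples of $\varrho^{-C_0-1}$ in $[0,T]$, with $q=C_0+2$, and use \eqref{apriori} in between. Together with \eqref{density}, this gives
\[
\limsup_{\lambda\to\infty}\mathbb P\Big(\sup_{t\le T}\|u^\lambda(t)\|_{\mathcal E}>\varrho^C\Big)\lesssim_T\varrho^{-1}
\]
for some $C>0$ and all $\varrho\geq2$.

Choose $\lambda_j\to\infty$ such that $(u_0^{\lambda_j},\A(u_0^{\lambda_j}))$ converges almost surely in $\mathcal E$. By Fatou's lemma, with probability $1-O_T(\varrho^{-1})$, we have $\sup_{t\le T}\|u^{\lambda_j}(t)\|_{\mathcal E}\le\varrho^C$ for infinitely many $j$. Letting $\varrho\to\infty$, we see that Lemma~\ref{lm:iterate} applies almost surely to some subsequence. Hence the full sequence $u^{\lambda_j}$ and the solutions with data $P_Nu_0$ converge almost surely in $C([0,T];\FL)$ to a common limit $u$. This holds simultaneously for all integers $T$.

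Finally, let $\varphi$ be a bounded continuous function on $\FL(\T)$. By \eqref{density} and Part 2,
\begin{align*}
\E\varphi(u(t))&=\lim_{j\to\infty}\E\big[\varphi(u^{\lambda_j}(t))f_{\lambda_j}(u_0^{\lambda_j})\big]\\
&=\lim_{j\to\infty}\E\big[\varphi(u_0^{\lambda_j})f_{\lambda_j}(u_0^{\lambda_j})\big]=\E\varphi(u_0).
\end{align*}
Thus $u(t)$ is again white noise.
\end{proof}

\end{document}
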